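\documentclass[twoside]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newcommand{\reptitle}{}
\newtheorem*{rep}{\reptitle}
\newenvironment{restate}[1]{\renewcommand{\reptitle}{#1}\begin{rep}}{\end{rep}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{question}[equation]{Question}
\newtheorem{discussion}[equation]{}

\renewcommand{\phi}{\varphi}
\newcommand{\dfb}[1]{{\rm D}_{b}^{f}(#1)}
\newcommand{\cat}[1]{\mathcal{#1}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\susp}{\Sigma}
\newcommand{\RGamma}{\mathbf{R}\Gamma}
\DeclareMathOperator{\coh}{H}
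\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gt}{gt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\level}{level}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\thick}{thick}

\title[Uniform bounds for generation time]{Uniform bounds for generation time\\over complete intersection rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be a locally complete intersection ring, essentially of finite type over a field or over the integers. We prove that the number of cones needed to build a fixed complex in the bounded derived category of $R$ from a complex $G$ is either infinite, or bounded by a constant that does not depend on $G$. It follows that the Orlov spectra of the bounded derived category and of the singularity category are finite. This answers a question of Orlov for smooth affine varieties. An artinian example shows that the hypothesis on the singularities cannot be dropped.
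\end{abstract}

\maketitle

\section{Introduction}

This paper is about the dependence of generation time on the generator. Let $R$ be a commutative noetherian ring, and $\dfb{R}$ the derived category of complexes with finitely generated total homology. The \emph{level} $\level_R^G(X)$ counts the steps needed to build $X$ from $G$ using cones; suspensions, finite sums and summands are free of charge. See \cite{BV,Ro,ABIM}.

For regular rings, Hopkins \cite{Ho} and Neeman \cite{Ne} showed that supports decide whether a level is finite. Stevenson \cite{St} extended this to complete intersections. Letz \cite{Le} proved that, over any $R$, both the finiteness and the value of a level can be read off at the completed local rings. None of these results limits how large a finite level can be. The bound that comes out of the proof of Hopkins and Neeman involves an exponent of nilpotence, and that exponent depends on $G$.

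The main result removes the dependence on $G$:

\begin{restate}{Theorem~\ref{main}}
Let $R$ be a locally complete intersection ring that is local, or is a quotient of a quasi-excellent regular ring of finite Krull dimension. For every $X$ in $\dfb{R}$ there is an integer $N$ such that every $G$ in $\dfb{R}$ satisfies
\[
\level_R^G(X) \leq N \quad\text{or}\quad \level_R^G(X) = \infty\,.
\]
\end{restate}

This covers all locally complete intersection rings essentially of finite type over a field or over $\BZ$. There is no condition on the characteristic, the codimension or the singular locus.

The \emph{Orlov spectrum} of a triangulated category is the set of generation times of its strong generators. Its minimum is the Rouquier dimension. Orlov \cite{Or} asked whether this set is bounded for the bounded derived category of a smooth quasi-projective scheme, and whether it is bounded for a singular one. For quasi-excellent rings as in the theorem we deduce that $\dfb{R}$ and all its Verdier quotients have finite Orlov spectrum; see Corollary~\ref{spectrum}. For regular rings the bound is explicit, and excellence is not needed:

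\begin{restate}{Theorem~\ref{regular}}
Let $R$ be a regular ring of Krull dimension $d$, with $1 \leq d < \infty$. Every $G$ in $\dfb{R}$ with full support has generation time less than $d(d+1)$.
\end{restate}

These statements should be compared with the theorem of Ballard, Favero and Katzarkov \cite{BFK} that the singularity category of an isolated hypersurface singularity has finite Orlov spectrum. Takahashi \cite{Ta} extended that theorem to uniformly dominant isolated singularities. In both settings every nonzero object of the singularity category generates the residue field, and the residue field generates everything. The first property fails for complete intersections of codimension at least two, and the second fails for non-isolated singularities.

Two more applications are a quantitative form of Pollitz's characterization of complete intersections \cite{Po}, and the finiteness of the Orlov spectra of the derived and stable categories of a finite $p$-group. In the other direction, Theorem~\ref{infinite} shows that $\dfb{R}$ has infinite Orlov spectrum for $R = k[x,y]/(x,y)^2$ with $k$ an infinite field. We do not know whether this happens for every ring that is not locally complete intersection, nor whether the bound $d(d+1)$ is optimal.

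The main tool is a uniform tensor nilpotence theorem. Hopkins and Neeman prove that a map of perfect complexes which vanishes over all fields is tensor nilpotent, and there the exponent is unbounded. We show that if the map vanishes over all \emph{valuation rings}, then the exponent is bounded in terms of the ring alone. The map that controls generation by $G$ satisfies this stronger hypothesis.

The passage from nilpotence to generation is that of Hopkins and Neeman. The nilpotence theorem is modeled on the Brian\c{c}on--Skoda theorem \cite{LS} and its uniform version \cite{Hu,MMRS}. The idea of combining a blow-up, a splitting in the derived category and Gabber's uniformization theorem is adapted from the work of Ma, McDonald, R.G.\ and Schwede \cite{MMRS} on ideals; see also \cite{Ao}.

Section~\ref{sec:level} collects what we need about level. The nilpotence theorem is proved in Section~\ref{sec:nilpotence} and applied to matrix factorizations in Section~\ref{sec:mf}. The main result and its applications are in Section~\ref{sec:ci}, and the example is in Section~\ref{sec:example}.

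\section{Level and the Orlov spectrum}\label{sec:level}

In this section $\cat{T}$ is a triangulated category with suspension $\susp$.

\subsection*{Level} Fix an object $G$. Set $\thick^0(G) = \{0\}$, and let $\thick^1(G)$ consist of the summands of finite sums of suspensions of $G$. For $n \geq 2$, let $\thick^n(G)$ consist of the summands of objects $X$ that fit into an exact triangle
\[
X' \to X \to X'' \to \susp X'
\]
with $X' \in \thick^{n-1}(G)$ and $X'' \in \thick^1(G)$. The union of these subcategories is the thick subcategory $\thick(G)$ generated by $G$.

\begin{definition}
The \emph{level} $\level^G(X)$ is the infimum of the integers $n$ with $X \in \thick^n(G)$. When it is finite, $G$ \emph{generates} $X$. In $\dfb{R}$ we write $\level_R^G(X)$.
\end{definition}

\begin{discussion}\label{levelRules}
The following rules are standard; see \cite[Section~2]{ABIM}. The third is a consequence of the second.
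\begin{enumerate}
\item An exact functor $\mathsf{f}$ satisfies $\level^{\mathsf{f}(G)}(\mathsf{f}(X)) \leq \level^G(X)$.
\item In an exact triangle as above, $\level^G(X) \leq \level^G(X') + \level^G(X'')$.
\item If $H \in \thick^m(G)$ and $X \in \thick^n(H)$, then $X \in \thick^{mn}(G)$.
\end{enumerate}
\end{discussion}

\begin{discussion}\label{localGlobal}
Let $R$ be a commutative noetherian ring, and $G$, $X$ objects in $\dfb{R}$. By the local to global principle \cite[Corollary~4.1]{Le},
\[
\level_R^G(X) = \sup_{\fm} \level_{\widehat{R_\fm}}^{\widehat{G_\fm}}(\widehat{X_\fm})\,,
\]
where $\fm$ runs over the maximal ideals of $R$.
\end{discussion}

\subsection*{Orlov spectrum} An object $G$ is a \emph{generator} of $\cat{T}$ if $\thick(G) = \cat{T}$. Its \emph{generation time} is
\[
\gt(G) = \inf\{n \geq 0 \mid \thick^{n+1}(G) = \cat{T}\}\,,
\]
and $G$ is a \emph{strong} generator if this is finite. The \emph{Orlov spectrum} of $\cat{T}$ is the set of generation times of the strong generators.

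\begin{lemma}\label{oneGenerator}
Suppose $\cat{T}$ has a strong generator $H$, and there is an integer $N$ with $\level^G(H) \leq N$ for every generator $G$. Then every generator of $\cat{T}$, or of a Verdier quotient of $\cat{T}$, has generation time less than $N(\gt(H)+1)$.
\end{lemma}
\begin{proof}
For $\cat{T}$ this is \ref{levelRules}(3). Let $\cat{S}$ be a thick subcategory, and let $G$ be a generator of $\cat{T}/\cat{S}$. Then $G$ and $\cat{S}$ together generate $\cat{T}$, so there is an object $S \in \cat{S}$ with $H \in \thick(G \oplus S)$. Thus $G \oplus S$ is a generator of $\cat{T}$. It remains to apply the quotient functor, which is essentially surjective and sends $G \oplus S$ to $G$.
\end{proof}

\section{Uniform tensor nilpotence}\label{sec:nilpotence}

In this section $A$ is a commutative noetherian ring, and tensor products are taken over $A$. A \emph{periodic complex} is a finitely generated projective $\BZ/2$-graded $A$-module $F$ with an odd endomorphism $\partial$ such that $\partial^2 = 0$. A bounded complex of finitely generated projective modules gives a periodic complex by reducing degrees modulo two.

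\begin{definition}
An even cycle $\phi$ in a periodic complex $F$ is \emph{integral} if, for every ring map $A \to V$ to a valuation ring, the image of $\phi$ in $F \otimes V$ is a boundary. Fields count as valuation rings.
\end{definition}

An integral cycle stays integral under base change.

\begin{theorem}\label{nilpotence}
Let $\phi$ be an integral cycle in a periodic complex $F$ over $A$.
\begin{enumerate}
\item If $A$ is regular and $\dim A \leq d$ for an integer $d \geq 1$, then $\phi^{\otimes d}$ is a boundary in $F^{\otimes d}$.
\item If $A$ is quasi-excellent of finite Krull dimension, then $\phi^{\otimes N}$ is a boundary in $F^{\otimes N}$ for an integer $N$ that depends only on $A$.
\end{enumerate}
\end{theorem}

\begin{example}
Let $F$ be the complex $A^r \to A$ given by generators of an ideal $I$, and let $\phi \in A$. The cycle $\phi$ is integral exactly when it lies in the integral closure of $I$, and $\phi^{\otimes n}$ is a boundary exactly when $\phi^n \in I$. So in this case the theorem is a form of the Brian\c{c}on--Skoda theorem.

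The exponent in (1) is optimal: take $I = (x_1^d,\dots,x_d^d)$ and $\phi = x_1 \cdots x_d$ in $k[x_1,\dots,x_d]$. Testing over fields alone gives no uniform exponent, as $I = (x^n)$ and $\phi = x$ in $k[x]$ show.
\end{example}

The proof uses two results from the literature.

\begin{discussion}\label{bhatt}
If $A$ is regular and $Y \to \Spec A$ is proper and surjective, then the map $A \to \RGamma(Y,\cat{O}_Y)$ is a split monomorphism in the derived category of $A$. This is the derived direct summand theorem; see \cite[Theorem~1.2]{Bh}.
\end{discussion}

\begin{discussion}\label{gabber}
Let $Z$ be an integral quasi-excellent noetherian scheme. There exist an integral scheme $Y$, a proper, surjective and generically finite map $Y \to Z$, and a finite open cover of $Y$, each of whose members maps over $Z$ to a regular $Z$-scheme of finite type. This is Gabber's uniformization theorem \cite[VII, Th\'eor\`eme~1.1]{ILO}, combined with the description of coverings in \cite[II, Th\'eor\`eme~3.2.1]{ILO}.
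\end{discussion}

\subsection*{Annihilation} Let $F$ be a periodic complex and $C$ a bounded complex of arbitrary $A$-modules. Then $F \otimes C$ is a $\BZ/2$-graded complex. A bounded acyclic complex has a finite filtration with contractible quotients. Since $F$ is flat, it follows that $F \otimes C$ is acyclic whenever $C$ is. Hence $\coh(F \otimes -)$ is a homological functor on the bounded derived category ${\rm D}_b(\Mod A)$ of all modules.

We say an even cycle $\phi \in F$ \emph{annihilates} an object $C$ of ${\rm D}_b(\Mod A)$ if the map
\[
\phi \otimes - \colon \coh(F' \otimes C) \to \coh(F \otimes F' \otimes C)
\]
is zero for every periodic complex $F'$. This map is natural in $C$. So the objects annihilated by $\phi$ are closed under suspensions, finite sums and summands. A cycle that annihilates $A$ is a boundary, as one sees by taking $F' = A$.

\begin{lemma}\label{annihilation}
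Let $\phi$ and $\psi$ be even cycles in periodic complexes.
\begin{enumerate}
\item If $\phi$ becomes a boundary over a commutative $A$-algebra $B$, then $\phi$ annihilates every $B$-module.
\item Let $C' \to C \to C'' \to \susp C'$ be an exact triangle. If $\phi$ annihilates $C'$ and $\psi$ annihilates $C''$, then $\phi \otimes \psi$ annihilates $C$.
\item Let $Y$ be a separated $A$-scheme covered by affine open subsets $U_1,\dots,U_m$. If $\phi$ becomes a boundary over each $\cat{O}_Y(U_i)$, then $\phi^{\otimes m}$ annihilates $\RGamma(Y,\cat{O}_Y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Write $\phi = \partial\beta$ over $B$. If $M$ is a $B$-module and $u$ is a cycle in $F' \otimes M$, then $\phi \otimes u = \partial(\beta \otimes u)$.

(2) Let $F''$ be the complex containing $\psi$, and let $u \in \coh(F' \otimes C)$. The class $\psi \otimes u$ maps to zero in $\coh(F'' \otimes F' \otimes C'')$. So it comes from $\coh(F'' \otimes F' \otimes C')$, on which $\phi \otimes -$ is zero.

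(3) The alternating \v{C}ech complex of the cover represents $\RGamma(Y,\cat{O}_Y)$ and has $m$ terms. Each term is a finite sum of modules over the rings $\cat{O}_Y(U_i)$, so it is annihilated by $\phi$ according to (1). Now apply (2) to the brutal truncations.
\end{proof}

\subsection*{Proof of the nilpotence theorem} We first treat regular rings, and then reduce the general case to them.

\begin{proof}[Proof of Theorem~\ref{nilpotence}\,{\rm (1)}]
Being a boundary can be checked locally, so we may assume $A$ is local. Then $A$ is a domain; let $L$ be its fraction field. We view the differential from the odd part of $F$ to the even part as a matrix $\partial$, and $\phi$ as a column. Let $r$ be the rank of $\partial$ over $L$. Since $\phi$ is a boundary over $L$, it lies in the $L$-span of the columns of $\partial$. If $r = 0$, then $\phi = 0$; so assume $r \geq 1$.

Let $J$ and $J'$ be the ideals of $r \times r$ minors of $\partial$ and of the augmented matrix $(\partial \mid \phi)$, respectively. Let $Y$ be the blow-up of $\Spec A$ along $J'$. It is integral, and projective and birational over $A$.

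We claim $\phi$ becomes a boundary over $\cat{O}_{Y,y}$ for every $y \in Y$. Choose a valuation ring $V$ of $L$ that dominates $\cat{O}_{Y,y}$, and a generator $g$ of the principal ideal $J'\cat{O}_{Y,y}$. Over $V$ the column $\phi$ is a linear combination of the columns of $\partial$, so $JV = J'V = gV$. Thus there is an $r \times r$ minor $\Delta$ of $\partial$ such that $\Delta/g$ is a unit in $V$. By domination, $\Delta/g$ is a unit in $\cat{O}_{Y,y}$. The $r$ columns involved in $\Delta$ form a basis of the column space of $\partial$ over $L$. By Cramer's rule the coordinates of $\phi$ in this basis have the form $\Delta'/\Delta$ with $\Delta' \in J'$. These lie in $\cat{O}_{Y,y}$, which proves the claim.

The image of $\phi$ in the cokernel of $\partial$ on $Y$ therefore vanishes at all stalks. Hence $\phi$ is a boundary over every affine open subset of $Y$.

The closed fiber of $Y$ is projective of dimension at most $d-1$. So there are homogeneous elements $a_1,\dots,a_d$ of positive degree in the Rees algebra of $J'$ that have no common zero on the closed fiber. As $Y$ is proper over the local ring $A$, they have no common zero on $Y$. Thus $Y$ is covered by $d$ affine open subsets. By Lemma~\ref{annihilation}(3) the cycle $\phi^{\otimes d}$ annihilates $\RGamma(Y,\cat{O}_Y)$. By \ref{bhatt} it annihilates $A$, and so it is a boundary.
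\end{proof}

\begin{proof}[Proof of Theorem~\ref{nilpotence}\,{\rm (2)}]
Let $\cat{N}$ consist of the objects $C$ of ${\rm D}_b(\Mod A)$ for which there is an integer $N$ such that $\phi^{\otimes N}$ annihilates $C$ for \emph{all} integral cycles $\phi$ over $A$. By Lemma~\ref{annihilation}(2) this is a thick subcategory. We have to show $A \in \cat{N}$, and for that it suffices to show $A/\fp \in \cat{N}$ for every prime $\fp$. By noetherian induction we may assume $A/\fq \in \cat{N}$ for all primes $\fq \supsetneq \fp$.

Choose $Y \to \Spec(A/\fp)$ as in \ref{gabber}. After refining the cover, $Y$ is the union of affine open subsets $U_1,\dots,U_m$ such that $A \to \cat{O}_Y(U_i)$ factors through a regular $A$-algebra $B_i$ of finite type. Let $d \geq 1$ be an upper bound for the dimensions of the $B_i$. For any integral cycle $\phi$, part (1) shows that $\phi^{\otimes d}$ is a boundary over each $B_i$, hence over each $\cat{O}_Y(U_i)$. By Lemma~\ref{annihilation}(3) the cycle $\phi^{\otimes dm}$ annihilates $C = \RGamma(Y,\cat{O}_Y)$. Thus $C \in \cat{N}$.

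The complex $C$ of $A/\fp$-modules has finitely generated total homology. Its localization at $\fp$ is the function field of $Y$, a finite extension of the residue field at $\fp$. So there is a map $(A/\fp)^r \to C$, with $r \geq 1$, that is an isomorphism at $\fp$. The homology of its cone has a finite filtration by modules $A/\fq$ with $\fq \supsetneq \fp$. Therefore the cone lies in $\cat{N}$, and so does $A/\fp$.
\end{proof}

\section{Matrix factorizations}\label{sec:mf}

In this section $P$ is a commutative $\BZ$-graded ring concentrated in even cohomological degrees, and $W \in P$ is an element of degree two, possibly zero. We assume that the underlying ungraded ring is regular of finite Krull dimension $e$. Prime ideals are not required to be homogeneous, and tensor products are taken over $P$.

\subsection*{Support} A \emph{matrix factorization} of $W$ is a finitely generated projective graded $P$-module $X$ with an endomorphism $\partial$ of degree one such that $\partial^2 = W\id_X$. These form a triangulated homotopy category $\MF(P,W)$.

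The tensor product of factorizations of $W$ and $W'$ is a factorization of $W + W'$, and it is exact in each variable. The dual $X^\vee = \Hom_P(X,P)$ is a factorization of $-W$. Reducing degrees modulo two turns a factorization of $0$ into a periodic complex over the ungraded ring $P$. Note that a homogeneous cycle which is a boundary in this periodic complex is the boundary of a homogeneous element.

For a prime $\fq$ containing $W$, with residue field $\kappa(\fq)$, the object $X \otimes \kappa(\fq)$ is a periodic complex of vector spaces. The \emph{support} of $X$ is
\[
\supp X = \{\fq \in \Spec P \mid W \in \fq \text{ and } \coh(X \otimes \kappa(\fq)) \neq 0\}\,.
\]
The functors $\coh(- \otimes \kappa(\fq))$ are homological. So if $G$ generates $X$, then $\supp X \subset \supp G$.

\begin{lemma}\label{annihilator}
For $X \in \MF(P,W)$, let $I$ be the ideal of elements $s \in P$ such that $s\id_X$ is null-homotopic. Then $I$ is homogeneous, $W \in I$ and $V(I) \subset \supp X$.
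\end{lemma}
\begin{proof}
The ideal $I$ is the annihilator of the class of $\id_X$ in the graded module $\coh(\Hom_P(X,X))$, so it is homogeneous. Let $h$ be equal to $\partial$ on the even part of $X$ and to zero on the odd part. Then $\partial h + h\partial = W\id_X$, so $W \in I$.

Suppose $\fq$ contains $W$ and $X \otimes \kappa(\fq)$ is acyclic. Lift a contracting homotopy to an odd endomorphism $h$ of $X_\fq$. The map $u = \partial h + h\partial$ commutes with $\partial$, and it is invertible by Nakayama's lemma. So $u^{-1}h$ contracts $X_\fq$, and $I \not\subset \fq$.
\end{proof}

The next lemma is well known; compare \cite[Theorem~5.5]{ABIM}.

\begin{lemma}\label{levelOverP}
Every $M \in \MF(P,0)$ satisfies $\level^P(M) \leq e + 1$.
\end{lemma}
\begin{proof}
First let $M$ be acyclic, with module of cycles $Z$. Up to a shift, $Z$ is an $e$-th syzygy of itself. So $Z$ is projective and $M$ is contractible.

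If $\coh(M)$ is projective, there is a map $\coh(M) \to M$ with acyclic cone, and thus $\level^P(M) \leq 1$. Otherwise choose a finitely generated graded free module with a map to $M$ that is surjective in homology. The homology of the cone is a shift of a first syzygy of $\coh(M)$. The claim follows by induction on the projective dimension of $\coh(M)$, which is at most $e$.
\end{proof}

\subsection*{From nilpotence to level} Fix $G \in \MF(P,W)$. The evaluation map $G^\vee \otimes G \to P$ is a morphism in $\MF(P,0)$. Taking its cone gives an exact triangle
\[
G^\vee \otimes G \to P \xrightarrow{\ \phi_G\ } F \to \susp(G^\vee \otimes G)\,.
\]
We identify $\phi_G$ with the cycle $\phi_G(1)$ in $F$.

\begin{lemma}\label{integral}
Let $I \subset P$ be an ideal with $W \in I$ and $V(I) \subset \supp G$. Then the image of $\phi_G$ in $F \otimes P/I$ is an integral cycle over $P/I$.
\end{lemma}
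\begin{proof}
Let $P/I \to V$ be a map to a valuation ring with fraction field $L$. Then $D = G \otimes V$ is a periodic complex over $V$. The kernel of $P \to V$ lies in $\supp G$, so $\coh(D \otimes_V L) \neq 0$.

Finitely generated torsion-free $V$-modules are free. So the quotient $M$ of $D/\partial D$ by its torsion submodule is free. The differential induces a map $M \to D$ with free image, and hence its kernel $M'$ is a free $\BZ/2$-graded summand of $M$. The rank of $M'$ is the dimension of $\coh(D \otimes_V L)$, which is positive.

Choose a homogeneous basis element of $M'$ and lift it to a homogeneous element $z \in D$. Let $\lambda \colon D \to M \to M' \to V$ be the corresponding coordinate function. Then $\partial z = 0$, $\lambda\partial = 0$ and $\lambda(z) = 1$. So $\lambda \otimes z$ is a cycle that evaluates to $1$. This means $\phi_G$ becomes a boundary in $F \otimes V$.
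\end{proof}

\begin{lemma}\label{nilpotenceToLevel}
Let $X \in \MF(P,W)$. If $\phi_G^{\otimes n} \otimes X \colon X \to F^{\otimes n} \otimes X$ is zero in $\MF(P,W)$, then $\level^G(X) \leq n(e+1)$.
\end{lemma}
\begin{proof}
The map in question is the composition of the maps
\[
\phi_G \otimes \id \colon F^{\otimes j} \otimes X \to F^{\otimes (j+1)} \otimes X \quad\text{for } 0 \leq j < n\,.
\]
The cone of the $j$-th map is $\susp(G \otimes M_j)$, where $M_j = G^\vee \otimes F^{\otimes j} \otimes X$ is a factorization of $-W + W = 0$. Applying the exact functor $G \otimes -$ to Lemma~\ref{levelOverP} gives $\level^G(G \otimes M_j) \leq e + 1$. By the octahedral axiom, the cone of the composition has level at most $n(e+1)$. As the composition is zero, $\susp X$ is a summand of this cone.
\end{proof}

\subsection*{Uniform bounds} The case of regular rings now follows directly.

\begin{theorem}\label{regular}
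Let $R$ be a regular ring of Krull dimension $d$, with $1 \leq d < \infty$. Every $G$ in $\dfb{R}$ with full support has generation time less than $d(d+1)$.
\end{theorem}
\begin{proof}
Take $P = R$ in degree zero and $W = 0$, so that $\MF(P,W) \simeq \dfb{R}$. The cycle $\phi_G$ is integral by Lemma~\ref{integral}, applied with $I = 0$. By Theorem~\ref{nilpotence}(1) the morphism $\phi_G^{\otimes d}$ is zero. Now Lemma~\ref{nilpotenceToLevel} gives $\level_R^G(X) \leq d(d+1)$ for every $X$.
\end{proof}

Every generator of $\dfb{R}$ has full support, and its generation time is at least $d$; see \cite{Mi}. So for a regular ring the Orlov spectrum of $\dfb{R}$ lies in the interval from $d$ to $d^2 + d - 1$.

\begin{theorem}\label{uniformMF}
Assume in addition that $P$ is quasi-excellent. For every $X \in \MF(P,W)$ there is an integer $N$ such that $\level^G(X) \leq N$ for all $G \in \MF(P,W)$ with $\supp X \subset \supp G$.
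\end{theorem}
\begin{proof}
Let $I$ be the ideal from Lemma~\ref{annihilator}, and let $s_1,\dots,s_r$ be homogeneous generators of $I$. Let $K \in \MF(P,0)$ be the tensor product of the cones of the $s_i$, and $\iota \colon P \to K$ the natural map. Each $s_i$ acts as zero on $X$, and hence on $M \otimes X$ for every $M \in \MF(P,0)$. It follows by induction on $r$ that $\iota \otimes X \colon X \to K \otimes X$ is a split monomorphism.

Let $N_0$ be the integer that Theorem~\ref{nilpotence}(2) provides for the ring $P/I$, and set $n = (r+1)N_0$. This number does not depend on $G$.

Now suppose $\supp X \subset \supp G$. By Lemmas~\ref{annihilator} and \ref{integral}, the cycle $\phi_G$ is integral over $P/I$. So $\phi_G^{\otimes N_0}$ becomes a boundary over $P/I$, and by Lemma~\ref{annihilation}(1) it annihilates all $P/I$-modules.

Since the $s_i$ have even degrees, the periodic complex underlying $K$ is that of the ordinary Koszul complex on $s_1,\dots,s_r$. This Koszul complex has at most $r+1$ nonzero homology modules, and all of them are $P/I$-modules. By Lemma~\ref{annihilation}(2) it is annihilated by $\phi_G^{\otimes n}$. In particular $\phi_G^{\otimes n} \otimes 1$ is a boundary in $F^{\otimes n} \otimes K$. That is, the morphism $\phi_G^{\otimes n} \otimes \iota$ is zero in $\MF(P,0)$. Tensoring with $X$ shows that the composition
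\[
X \to F^{\otimes n} \otimes X \to F^{\otimes n} \otimes K \otimes X
\]
is zero. The second map is a split monomorphism, so the first map is zero. By Lemma~\ref{nilpotenceToLevel} one can take $N = n(e+1)$.
\end{proof}

\section{Complete intersections}\label{sec:ci}

A noetherian local ring is \emph{complete intersection} if its completion is the quotient of a regular local ring by a regular sequence. A noetherian ring is \emph{locally complete intersection} if all its localizations at primes are complete intersection.

\begin{discussion}\label{equivalence}
Let $Q$ be a regular ring of finite Krull dimension, and let $f_1,\dots,f_c$ be a regular sequence in $Q$. Set $P = Q[\chi_1,\dots,\chi_c]$, with each $\chi_i$ of degree two, and $W = \sum f_i\chi_i$. There is an equivalence of triangulated categories
\[
\dfb{Q/(f_1,\dots,f_c)} \simeq \MF(P,W)\,;
\]
see \cite[Section~7]{BS}. In that reference the variables have degree one and a factorization is a pair of graded modules. Placing the two modules in even and odd degrees gives the convention used here.
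\end{discussion}

\begin{theorem}\label{main}
Let $R$ be a locally complete intersection ring that is local, or is a quotient of a quasi-excellent regular ring of finite Krull dimension. For every $X$ in $\dfb{R}$ there is an integer $N$ such that every $G$ in $\dfb{R}$ satisfies
\[
\level_R^G(X) \leq N \quad\text{or}\quad \level_R^G(X) = \infty\,.
\]
\end{theorem}
\begin{proof}
First assume $R = Q/(f_1,\dots,f_c)$ as in \ref{equivalence}, with $Q$ quasi-excellent. Then $P$ is a quasi-excellent regular ring of finite Krull dimension. We view $X$ and $G$ as matrix factorizations. If $G$ generates $X$, then $\supp X \subset \supp G$, and the claim is Theorem~\ref{uniformMF}.

Next let $R$ be local. Complete local rings are excellent, so the first case applies to $\widehat{R}$. By \ref{localGlobal} level is unchanged by completion. So the integer obtained for $\widehat{X}$ also works for $X$.

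Finally let $R = Q/J$, with $Q$ quasi-excellent and regular of finite Krull dimension. At each prime containing $J$, the ideal $J$ is generated by a regular sequence; see \cite[Theorem~2.3.3]{BH}. The same then holds in a neighborhood of that prime. So $\Spec R$ is covered by finitely many open subsets $\Spec R_{g_i}$ such that the first case applies to each $R_{g_i}$. Let $N_i$ be the integer obtained for $X_{g_i}$.

Suppose $G$ generates $X$. Then $G_{g_i}$ generates $X_{g_i}$, with level at most $N_i$. For every maximal ideal $\fm$, the map $R \to \widehat{R_\fm}$ factors through some $R_{g_i}$. Now \ref{levelRules}(1) and \ref{localGlobal} yield $\level_R^G(X) \leq \max_i N_i$.
\end{proof}

\subsection*{Applications} The first application concerns Orlov's question.

\begin{corollary}\label{spectrum}
Let $R$ be a quasi-excellent ring that satisfies the hypothesis of Theorem~\ref{main}. There is an integer that bounds the generation time of every generator of $\dfb{R}$ and of every generator of a Verdier quotient of $\dfb{R}$.

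In particular, the Orlov spectrum is finite for $\dfb{R}$, for the singularity category of $R$, and for the bounded derived category of coherent sheaves on any open subscheme of $\Spec R$.
\end{corollary}
\begin{proof}
As $R$ is quasi-excellent of finite Krull dimension, $\dfb{R}$ has a strong generator $H$ by Aoki's theorem \cite{Ao}. Apply Theorem~\ref{main} to $X = H$, and then use Lemma~\ref{oneGenerator}. The singularity category and the category attached to an open subscheme are Verdier quotients of $\dfb{R}$.
\end{proof}

Let $R$ be a noetherian local ring, and $K$ the Koszul complex on a generating set of its maximal ideal. Then $R$ is complete intersection if and only if every nonzero object of $\dfb{R}$ generates $K$; see \cite{DGI,Po} and \cite[Section~5]{Le}. Taking $X = K$ in Theorem~\ref{main} makes this uniform:

\begin{corollary}
A noetherian local ring $R$ is complete intersection if and only if there is an integer $N$ with $\level_R^G(K) \leq N$ for all nonzero $G$ in $\dfb{R}$. \qed
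\end{corollary}

The theorem also has a consequence in modular representation theory.

\begin{corollary}
Let $k$ be a field of characteristic $p > 0$ and $\Gamma$ a finite $p$-group. The bounded derived category and the stable category of finitely generated $k\Gamma$-modules have finite Orlov spectra.
\end{corollary}
\begin{proof}
The trivial module $k$ is a strong generator of $\dfb{k\Gamma}$. By a theorem of Carlson \cite{Ca}, it is a summand of a module that has a finite filtration by modules induced from elementary abelian subgroups. Hence $H = \bigoplus_E k[\Gamma/E]$ is a strong generator as well, where $E$ runs over the elementary abelian subgroups of $\Gamma$.

Let $G$ be a generator of $\dfb{k\Gamma}$. Its restriction to $E$ generates $k$, and $kE$ is an artinian complete intersection. By Theorem~\ref{main} it does so with level at most $N_E$, for an integer $N_E$ independent of $G$. Inducing back to $\Gamma$ shows that $k[\Gamma/E]$ has level at most $N_E$ with respect to $G \otimes_k k[\Gamma/E]$. A composition series of $k[\Gamma/E]$ shows that this tensor product has level at most $[\Gamma : E]$ with respect to $G$.

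So $\level^G(H)$ is bounded independently of $G$. The stable category is a Verdier quotient of $\dfb{k\Gamma}$, and Lemma~\ref{oneGenerator} gives both claims.
\end{proof}

\section{A ring with infinite Orlov spectrum}\label{sec:example}

Theorem~\ref{main} does not extend to all singularities, even in dimension zero.

\begin{theorem}\label{infinite}
Let $k$ be an infinite field and $R = k[x,y]/(x,y)^2$. For every $n \geq 2$ there is a generator $G$ of $\dfb{R}$ with $\level_R^G(k) \geq n$. In particular, the Orlov spectrum of $\dfb{R}$ is infinite.
\end{theorem}
\begin{proof}
The residue field $k$ is a strong generator of $\dfb{R}$, so all generators are strong, and the second claim follows from the first.

The algebra $\Ext_R^*(k,k)$ is the free associative algebra $U = k\langle a,b\rangle$ on two generators of degree one. Choosing cocycles for $a$ and $b$ gives a quasi-isomorphism from $U$, with zero differential, to the derived endomorphism algebra of $k$. By \cite{Ke}, the category $\dfb{R}$ is then equivalent to the category of perfect dg right $U$-modules, with $k$ corresponding to $U$. We work in the latter category.

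\emph{A lower bound for level.} Let $\Lambda$ be the algebra of upper triangular $n \times n$ matrices over $k$. Choose $q \in k^\times$ such that $q,q^2,\dots,q^n$ are distinct, and let $\alpha$ be the diagonal matrix with these entries. Let $\nu$ be the nilpotent Jordan block. Then $\nu\alpha = q\alpha\nu$, and $\alpha$ and $\nu$ generate $\Lambda$. With $t$ a variable of degree one, define a map of graded algebras
\[
U \to \Lambda[t^{\pm 1}] \quad\text{by}\quad a \mapsto \alpha t\,, \quad b \mapsto (1+\nu)t\,.
\]
For homogeneous $u \in U$, write $\bar{u} \in \Lambda$ for the image of $u$ with $t$ set to $1$.

Let $T$ be the span of $1$, $\alpha$ and $\nu$. The image in $\Lambda$ of the degree two part of $U$ contains $\alpha T = T\alpha$. So the image of the degree $2m$ part contains $\alpha^m T^m$, which is all of $\Lambda$ for large $m$. Fix a degree $\delta$ in which $u \mapsto \bar{u}$ is surjective, and a $k$-linear section of this surjection. We use the section to lift matrices over $\Lambda$ to matrices over $U$ with entries of degree $\delta$.

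The functor $h(X) = \coh^0(X \otimes^{\mathbf{L}}_U \Lambda[t^{\pm 1}])$ to right $\Lambda$-modules is homological, and $h(\susp X) \cong h(X)$. The Loewy length of $h(X)$ is therefore subadditive in exact triangles. The module $h(U) = \Lambda$ has Loewy length $n$. It follows that $\level^G(U) \geq n$ whenever $h(G)$ is semisimple. So it is enough to find a generator $G$ with $h(G)$ semisimple.

For a matrix $\theta$ over $U$ with entries of degree $\delta$, let $C(\theta)$ be the cone of the corresponding map of free modules. If $\bar\theta$ is injective, then $h(C(\theta))$ is the cokernel of $\bar\theta$.

\emph{Three matrices over $\Lambda$.} Let $S$ be the direct sum of the composition factors of the module $\Lambda$, counted with multiplicity. Each simple module occurs in $S$ at least once and at most $n$ times. So there is a surjection $\Lambda^{n+1} \to S$. Its kernel is projective, since $\Lambda$ is hereditary, and it has the same composition factors as $\Lambda^n$. The Cartan matrix of $\Lambda$ is invertible, so the kernel is isomorphic to $\Lambda^n$. This gives an injective map $\bar\sigma \colon \Lambda^n \to \Lambda^{n+1}$ with cokernel $S$.

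The map $\bar\tau = (\bar\sigma \ \ \id) \colon \Lambda^n \oplus \Lambda^{n+1} \to \Lambda^{n+1}$ is a split surjection; let $Z$ be its kernel. Each of the factors in a composition series of $Z$ is a summand of $S$. Adding their complements yields a semisimple module $S'$ such that $M = Z \oplus S'$ has a finite filtration with all quotients isomorphic to $S$. By the horseshoe lemma, $M$ is the cokernel of an injective block upper triangular matrix $\bar\lambda$ whose diagonal blocks are all equal to $\bar\sigma$.

Compose a retraction $\Lambda^n \oplus \Lambda^{n+1} \to Z$ with the inclusion $Z \to M$, and lift the result to a map $\bar\mu$ into the target of $\bar\lambda$. Set
\[
\bar\theta = \begin{pmatrix} \bar\lambda & \bar\mu \\ 0 & \bar\tau \end{pmatrix}.
\]
The connecting map in the snake lemma, from the kernel of $\bar\tau$ to the cokernel of $\bar\lambda$, is the inclusion $Z \to M$. Hence $\bar\theta$ is injective with cokernel $S'$.

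\emph{The generator.} Let $\sigma$, $\tau$ and $\theta$ be the lifts of these matrices to $U$, and set $G = C(\sigma) \oplus C(\theta)$. Then $h(G) = S \oplus S'$ is semisimple.

The matrix $\theta$ is block upper triangular. One of its diagonal blocks is $\tau$ and the others are $\sigma$, so $G$ generates $C(\tau)$. The matrix $\tau$ is obtained from $\sigma$ by adding $n+1$ columns, so the cone of the natural map $C(\sigma) \to C(\tau)$ is a suspension of $U^{n+1}$. Thus $G$ generates $U$, and it is the required generator.
\end{proof}

The proof uses that $\Ext_R^*(k,k)$ has large noncommutative quotients. We do not know of a substitute that works for every ring which is not complete intersection, and so the following is left open.

\begin{question}
Let $R$ be essentially of finite type over a field. If the Orlov spectrum of $\dfb{R}$ is finite, must $R$ be locally complete intersection?
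\end{question}

\end{document}
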